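\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}

\title{Sets of every density without large sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dahia, Marciano and Souza showed that, for $n^{-\alpha}<\delta\le 1-c$, some subset of $[n]$ of density $\delta$ contains no sumset $A+B$ with both summands of size $(3+o(1))\log n/\log(1/\delta)$. We remove the restriction on the density at a small cost. For every $0<\delta<1$, we construct such a set for summands of size
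\[
\frac{(\log n)^{1+\gamma}}{1-\delta}\exp\bigg(C_\gamma\Big(\log\log\frac{3}{1-\delta}\Big)^3\bigg),
\]
where $\gamma>0$ is arbitrary. Neither the exponent $1$ of $\log n$ nor that of $1/(1-\delta)$ can be lowered. This proves a conjecture of Alon on Cayley sum graphs of cyclic groups for all edge densities above $\exp(-\exp((\log\log n)^{1/3}))$, and up to a factor $\exp(O((\log\log n)^3))$ in general. For $1/n\le\delta\le 1-(\log n)^{-2+\gamma}$ we also replace the constant $3$ by $2$, and allow summands of different sizes.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Confirming a conjecture of Erd\H{o}s, Moreira, Richter and Robertson~\cite{MRR} showed that a set of natural numbers with positive upper density always contains a sumset
\[
A+B=\{a+b: a\in A,\ b\in B\}
\]
with $A$ and $B$ infinite. To study the finite version of this statement, Kra, Moreira, Richter and Robertson~\cite[Section 4.3]{KMRR} introduced $\phi(\delta,n)$. It is the largest $k$ such that each $S\subset[n]$ with $|S|\ge\delta n$ contains the sum of two $k$-element subsets of $[n]$. They conjectured that $\phi(\delta,n)$ has order $\log n$ when $\delta$ is fixed. Writing
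\[
L=\frac{\log n}{\log(1/\delta)},
\]
Hern\'andez and Hetzel~\cite{HH} proved that $\phi(\delta,n)\ge(1-o(1))L$. Dahia, Marciano and Souza~\cite{DMS} then settled the conjecture by showing that
\begin{equation}\label{eq:DMS}
\phi(\delta,n)\le(3+\gamma)L\qquad\text{for}\qquad n^{-\alpha}<\delta\le1-c,
\end{equation}
where $\gamma,c>0$ are fixed, $\alpha=\alpha(\gamma,c)>0$ and $n$ is large.

The assumption $\delta\le1-c$ leaves out the densities at which sumsets are hardest to avoid. Our main result makes no assumption on $\delta$.

\begin{theorem}\label{thm:main}
For every $0<\gamma\le1$ there is $C>0$ with the following property. If $n$ is sufficiently large, then for every $0<\delta<1$ there is $S\subset[n]$ with $|S|\ge\delta n$ that contains no sumset $A+B$ with $A,B\subset\ZZ$ and
\begin{equation}\label{eq:main}
\min\{|A|,|B|\}\ge\frac{(\log n)^{1+\gamma}}{1-\delta}\exp\bigg(C\Big(\log\log\frac{3}{1-\delta}\Big)^3\bigg).
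\end{equation}
\end{theorem}

For $1/2\le\delta\le1-(\log n)/n$, Proposition~\ref{prop:lower} gives a lower bound of order $(\log n)/(1-\delta)$. Hence $\phi(\delta,n)=L^{1+o(1)}$ throughout this range, and more precisely
\[
\phi(\delta,n)=\frac{(\log n)^{1+o(1)}}{1-\delta}\qquad\text{whenever}\qquad\log\log\frac{3}{1-\delta}=o\big((\log\log n)^{1/3}\big).
\]

Theorem~\ref{thm:main} is weaker than \eqref{eq:DMS} for fixed $\delta$. Our second result improves both the constant and the range in \eqref{eq:DMS}.

\begin{theorem}\label{thm:constant}
Let $0<\gamma\le1/2$, let $n$ be sufficiently large, and let $1/n\le\delta\le1-(\log n)^{-2+\gamma}$. There is $S\subset[n]$ with $|S|\ge\delta n$ such that all non-empty $A,B\subset\ZZ$ with $A+B\subset S$ satisfy
\[
\frac1{|A|}+\frac1{|B|}>\frac{1-\gamma}{L}.
\]
In particular, $\phi(\delta,n)\le(2+o(1))L$ in this range.
\end{theorem}

Thus $|A|\le(1+o(1))L$ as soon as $|B|/L\to\infty$. For fixed $\delta$, no set $S$ achieves a constant smaller than $1$ here (see Section~\ref{sec:proofs}). Together, the two theorems give a form of the conjecture of~\cite{KMRR} that is uniform in the density.

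\begin{corollary}\label{cor:uniform}
For every $\gamma>0$ there are $c,C>0$ such that
\[
\frac{c}{1-\delta}\le\frac{\phi(\delta,n)}{\log n}\le\frac{C}{(1-\delta)^{1+\gamma}}
\]
for all sufficiently large $n$ and all $1/2\le\delta\le1-(\log n)/n$.
\end{corollary}

When $\delta$ is close to $1$, the problem is one about sparse Cayley sum graphs. The Cayley sum graph of $T\subset\ZZ/n\ZZ$ joins distinct $x$ and $y$ when $x+y\in T$. Alon~\cite[Conjecture 4.4]{Alon} conjectured that, for every $1\le t\le n$, some $T$ of size $t$ gives a graph with independence number at most $(n/t)(\log n)^{O(1)}$. Progress has come from taking $T$ to be a $p$-random set. Green~\cite{Green} and Green and Morris~\cite{GM} treated $p=1/2$. Campos, Dahia and Marciano~\cite{CDM} reached $p\ge(\log n)^{-1/80}$, and Nenadov~\cite{Nenadov} improved the exponent to $-1/3+o(1)$. For general $p$, Alon and Pham~\cite{AP} proved the bound $p^{-3/2}(\log n)^{O(1)}$.

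The closest result to ours is a recent theorem of Li~\cite[Theorem 1.6]{Li} on edges between pairs of sets in random Cayley graphs. Applied to $A$ and $-B$, it gives $\phi(\delta,n)=O(L)$ for $1/2\le\delta\le1-(\log n)^{-2+\gamma}$, but only $\phi(\delta,n)\le(1-\delta)^{-3/2-o(1)}$ once $1-\delta\le(\log n)^{-2}$. Theorem~\ref{thm:main} lowers the exponent $3/2$ to $1$, and has the following consequence.

\begin{corollary}\label{cor:alon}
For every $\gamma>0$ there is $C>0$ such that, for all large $n$ and all integers $1\le t\le n$, the Cayley sum graph of some $t$-element subset of $\ZZ/n\ZZ$ has independence number at most
\[
\frac nt(\log n)^{1+\gamma}\exp\Big(C\big(\log\log(3n/t)\big)^3\Big).
\]
\end{corollary}

So Alon's conjecture holds in $\ZZ/n\ZZ$ for $t\ge n\exp(-\exp((\log\log n)^{1/3}))$, and it holds for all $t$ up to a factor $\exp(O((\log\log n)^3))$. We do not prove the conjecture in full.

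The set in Theorem~\ref{thm:main} is not random. We build its complement recursively, by reducing to the same problem in a shorter interval. If $A$ and $B$ are sparse, we reduce them modulo an integer that identifies few of their elements. If they are dense, we find a modulus in which they are equidistributed, and pass to a residue class. The difficulty is to find one short list of moduli that serves all $A$ and $B$.

The ideas for this come from the theory of randomness extractors. Wigderson and Zuckerman~\cite{WZ} used extractors to build sparse graphs with an edge between any two large sets. Our moduli are modelled on Trevisan's extractor~\cite{Trevisan}, which rests on the Nisan--Wigderson generator~\cite{NW}. We use the weak designs of Raz, Reingold and Vadhan~\cite{RRV}, and the observation of Ta-Shma, Umans and Zuckerman~\cite{TUZ} that the advice in Trevisan's argument is a lossless condenser. Those constructions can be made linear over $\mathbb{F}_2$, but carries make them expensive to transfer to $\ZZ$. We therefore replace the bits of a codeword by residues modulo primes, and list decoding by two sieve estimates. Carries then cost only a factor of $2$ in each round of the recursion.

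Section~\ref{sec:reductions} sets up the recursion, and Section~\ref{sec:moduli} constructs the moduli. In Section~\ref{sec:quasi} we obtain a bound that loses a factor $\exp(O((\log\log n)^3))$, and in Section~\ref{sec:linear} we make the dependence on $\log n$ almost linear. Section~\ref{sec:cover}, which is independent of these, contains the counting argument behind Theorem~\ref{thm:constant}. The results above are deduced in Section~\ref{sec:proofs}, and Section~\ref{sec:remarks} discusses what remains open. Logarithms are natural unless a base is shown.

\section{Two ways to shorten the interval}\label{sec:reductions}

This section contains the two reductions that drive the recursion. For reals $r\ge0$ and $k>0$, an \emph{$(r,k)$-set} is a set of at least $k$ integers with diameter less than $e^r$. An \emph{$(r,k)$-blocker} is a periodic set $T\subset\ZZ$ that meets $A+B$ for all $(r,k)$-sets $A$ and $B$. Every translate of a blocker is again a blocker. Define
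\[
\psi(r,k)=k\cdot\inf\{\text{density of }T: T\text{ is an $(r,k)$-blocker}\}
\qquad\text{and}\qquad
\Psi(r)=\sup_{k>0}\psi(r,k).
\]
Both functions are non-decreasing in $r$. Since $\ZZ$ is always a blocker, and $\varnothing$ is one when $k>e^r+1$, we have $\Psi(r)\le e^r+1$.

In the next two lemmas, $\cM$ is a finite set of positive integers. It is enough to check their hypotheses for sets of size exactly $\lceil k\rceil$.

\begin{lemma}\label{lem:hash}
Let $D\ge1$, and suppose that $m\le e^{r'}$ for all $m\in\cM$. Suppose also that for all $(r,k)$-sets $A,B$ there is $m\in\cM$ such that each of $A$ and $B$ meets at least $k/D$ residue classes modulo $m$. Then
\[
\psi(r,k)\le2D|\cM|\,\psi(r',k/D).
\]
\end{lemma}

\begin{proof}
Take an $(r',k/D)$-blocker, of density $\tau$ say. By averaging, for each $m\in\cM$ it has a translate $T_m$ with at most $2m\tau$ elements in $[0,2m)$. The set
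\[
T=\bigcup_{m\in\cM}\Big(\big(T_m\cap[0,2m)\big)+m\ZZ\Big)
\]
is periodic and has density at most $2|\cM|\tau$. Given $A$ and $B$, choose $m$ as in the hypothesis. Their least non-negative residues modulo $m$ form two $(r',k/D)$-sets, whose sumset lies in $[0,2m)$ and meets $T_m$. Hence $A+B$ meets $T$.
\end{proof}

\begin{lemma}\label{lem:restrict}
Suppose that $m\ge e^{r-r'}$ for all $m\in\cM$. Suppose also that for all $(r,k)$-sets $A,B$ there are $m\in\cM$ and $u\in\ZZ$ such that both $A\cap(u+m\ZZ)$ and $B\cap(-u+m\ZZ)$ have at least $k/(2m)$ elements. Then
\[
\psi(r,k)\le2|\cM|\,\Psi(r').
\]
\end{lemma}

\begin{proof}
For each $m\in\cM$, take an $(r',k/(2m))$-blocker $T_m$ of density $\tau_m$, and let $T$ be the union of the dilates $\{mx:x\in T_m\}$. Given $A$ and $B$, choose $m$ and $u$ as in the hypothesis. Then $\{x:mx+u\in A\}$ and $\{x:mx-u\in B\}$ are $(r',k/(2m))$-sets, so $A+B$ meets $T$. The density of $T$ is at most $\sum_m\tau_m/m$, and the infimum of the possible values of $\tau_m/m$ is at most $2\Psi(r')/k$.
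\end{proof}

\section{Building moduli from a design}\label{sec:moduli}

We now construct the moduli, and prove the entropy estimate that controls how many residue classes a set meets. The moduli are products of primes, selected by means of the following weak design.

\begin{lemma}[\cite{RRV}]\label{lem:design}
For all $h,\ell,w\in\NN$ there are $\ell$-element sets $J_1,\dots,J_h\subset[\ell]\times[w]$ such that, for every $j\in[h]$,
\[
\sum_{i<j}2^{|J_i\cap J_j|}\le e^{\ell/w}(j-1).
\]
\end{lemma}

\begin{proof}
Choose the sets in turn, each as the graph of a function $[\ell]\to[w]$. If the $j$th function is uniformly random, then each term of the sum has expectation $(1+1/w)^\ell\le e^{\ell/w}$.
\end{proof}

Let $\Lambda=[\ell]\times[w]$, let $I_1,\dots,I_h\subset\Lambda$ be sets of equal size, and put $Q=2^{|I_1|}$. We will take $I_j=J_j$ in Section~\ref{sec:quasi}, and $I_j=\Lambda\setminus J_j$ in Section~\ref{sec:linear}. Suppose that $P\ge3$ and that $[P,2P]$ contains at least $hQ$ primes. Fix distinct primes $p_{j,z}\in[P,2P]$, indexed by $j\in[h]$ and $z\in\{0,1\}^{I_j}$. For $y\in\{0,1\}^\Lambda$, set
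\[
p_j(y)=p_{j,\,y|_{I_j}}\qquad\text{and}\qquad m_j(y)=p_1(y)\cdots p_j(y),
\]
with $m_0(y)=1$. Let $W_j(y)$ be the least common multiple of the numbers $m_{j-1}(y')$, over all $y'$ that agree with $y$ outside $I_j$. Then $W_j(y)$ depends only on the coordinates of $y$ outside $I_j$, it is divisible by $m_{j-1}(y)$, and
\begin{equation}\label{eq:W}
W_j(y)\text{ is a product of }\sum_{i<j}2^{|I_i\cap I_j|}\text{ distinct primes.}
\end{equation}

We write $\EE_j$ for the average over the coordinates of $y$ in $I_j$, with the other coordinates held fixed. In this average $W_j(y)$ is constant, while $p_j(y)$ is uniform on a set of $Q$ primes. The next lemma is an entropy version of Gallagher's larger sieve~\cite{Gallagher}. In it, $H$ denotes Shannon entropy, and $|A\bmod W|$ is the number of classes modulo $W$ that meet $A$.

\begin{lemma}\label{lem:entropy}
Let $X$ be uniform on a non-empty set $A\subset\ZZ$ of diameter less than $e^r$, and let
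\[
H_j(y)=H\big(X\bmod p_j(y)\,\big|\,X\bmod m_{j-1}(y)\big).
\]
Then $0\le H_j(y)\le\log(2P)$ and $\sum_jH_j(y)\le\log|A|$. Moreover,
\begin{equation}\label{eq:entropy}
\EE_jH_j(y)\ge-\log\bigg(\frac{r}{Q\log P}+\frac{|A\bmod W_j(y)|}{|A|}\bigg).
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $H_j(y)$ are immediate, and by the chain rule their sum is the entropy of $X\bmod m_h(y)$, which is at most $\log|A|$.

Write $W=W_j(y)$. As $m_{j-1}(y)$ divides $W$, we have
\[
H_j(y)\ge H\big(X\bmod p_j(y)\,\big|\,X\bmod W\big).
\]
Given $X$, let $X'$ be uniform on $A\cap(X+W\ZZ)$. The entropy of a distribution is at least minus the logarithm of its collision probability. Applying this in each class modulo $W$, and using the convexity of $-\log$, we get
\[
\EE_jH_j(y)\ge-\log\EE_j\,\mathbb{P}\big(X\equiv X'\bmod p_j(y)\big).
\]
The event $X=X'$ has probability $|A\bmod W|/|A|$. Otherwise $0<|X-X'|<e^r$, so at most $r/\log P$ of the $Q$ possible primes divide $X-X'$. This proves \eqref{eq:entropy}.
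\end{proof}

\section{Blocking sumsets of every size}\label{sec:quasi}

In this section we prove the following bound, which already gives Theorem~\ref{thm:main} up to a quasi-polylogarithmic factor.

\begin{proposition}\label{prop:quasi}
There is $C_0>0$ such that $\Psi(r)\le\exp\big(C_0(\log r)^3\big)$ for all $r\ge2$.
\end{proposition}

Let $r$ be larger than a suitable absolute constant, and set
\[
\ell=\lceil1000\log_2r\rceil,\qquad w=100\ell,\qquad Q=2^\ell,\qquad P=r^2Q,\qquad\sigma=\log(2P).
\]
Then $1002\log r\le\sigma\le1003\log r$, and by the prime number theorem $[P,2P]$ contains at least $rQ$ primes. For any $h\le r$ we may therefore use the construction of Section~\ref{sec:moduli} with $I_j=J_j$. There are $2^{100\ell^2}=\exp(O((\log r)^2))$ vectors $y$. By \eqref{eq:W} and Lemma~\ref{lem:design},
\begin{equation}\label{eq:extra}
W_j(y)/m_{j-1}(y)\text{ has at most }0.011h\text{ prime factors.}
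\end{equation}
We deal first with sparse sets.

\begin{lemma}\label{lem:sparse}
If $k\le e^{0.9r}$, then $\psi(r,k)\le\exp\big(O((\log r)^2)\big)\Psi(0.99r)$.
\end{lemma}

\begin{proof}
Take $h=\lfloor0.95r/\sigma\rfloor$, and let $A$ be an $(r,k)$-set of size $\lceil k\rceil\le e^{0.91r}$. Let $\xi_j(y)$ be $1$ if $|A\bmod W_j(y)|<|A|/Q$, and $0$ otherwise. This does not depend on the coordinates of $y$ in $I_j$. When $\xi_j(y)=1$, \eqref{eq:entropy} gives
\[
\EE_j\big(\sigma-H_j(y)\big)\le\sigma-\log\frac{Q}{2r}=\log(4r^3)\le\frac{\sigma}{250}.
\]
Hence, for uniformly random $y$, the non-negative quantity $\sum_j\xi_j(y)(\sigma-H_j(y))$ has mean at most $h\sigma/250\le r/250$. If $\xi_j(y)=1$ for all $j$, then by Lemma~\ref{lem:entropy} this quantity is at least
\[
h\sigma-\log|A|\ge0.03r.
\]
By Markov's inequality, this happens for fewer than half of the vectors $y$.

Given two such sets $A$ and $B$, we can thus find $y$ and $i,j\in[h]$ such that $A$ meets at least $k/Q$ classes modulo $W_i(y)$, and $B$ meets at least $k/Q$ classes modulo $W_j(y)$. Both sets then meet at least $k/Q$ classes modulo $\operatorname{lcm}(W_i(y),W_j(y))$. By \eqref{eq:extra}, this number has at most $1.022h$ prime factors, so it is at most $e^{1.022h\sigma}\le e^{0.99r}$. There are at most $h^22^{100\ell^2}$ such moduli, and Lemma~\ref{lem:hash} with $D=Q$ completes the proof.
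\end{proof}

For dense sets we need equidistribution, which Lemma~\ref{lem:entropy} is too weak to give. We use instead the following estimate of large sieve type.

\begin{lemma}\label{lem:moment}
Let $\mathcal P$ be a set of $Q$ primes in $[P,2P]$. For each $p\in\mathcal P$, let $g_p:\ZZ\to[-1,1]$ have period $p$ and mean zero, and put $G=Q^{-1}\sum_{p\in\mathcal P}g_p$. Then an interval $I$ of $\lceil e^r\rceil$ integers contains at most $e^{0.8r}$ points $x$ with $G(x)>1/r$.
\end{lemma}

\begin{proof}
Let $t=\lfloor r/(4\sigma)\rfloor$, and expand $G^{2t}$ as an average of products $g_{p_1}\cdots g_{p_{2t}}$. If some prime occurs exactly once, then the product has mean zero, by the Chinese remainder theorem. Its period is at most $(2P)^{2t}\le e^{r/2}$, so its sum over $I$ is at most $e^{r/2}$. Every other tuple involves at most $t$ distinct primes, and there are at most $Q^tt^{2t}$ such tuples. Since $t\le r$, the number of points in question is at most
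\[
r^{2t}\sum_{x\in I}G(x)^{2t}\le r^{2t}e^{r/2}+2e^r\big(r^4/Q\big)^t.
\]
Here $r^{2t}\le e^{r/2000}$, while $Q/r^4\ge r^{996}\ge e^{0.99\sigma}$ and $t\sigma\ge0.24r$. The right-hand side is therefore at most $e^{0.8r}$.
\end{proof}

\begin{lemma}\label{lem:dense}
If $k>e^{0.9r}$, then $\psi(r,k)\le\exp\big(O((\log r)^2)\big)\Psi(0.99r)$.
\end{lemma}

\begin{proof}
Take $h=\lfloor0.02r/\sigma\rfloor$. Then $m_h(y)\ge P^h\ge e^{0.01r}$, and $W_j(y)\le e^{0.03r}$ by \eqref{eq:extra}. Let $X$ be uniform on an $(r,k)$-set $A$. Let $d_j(y)$ be the total variation distance between
\[
\big(X\bmod m_{j-1}(y),\ X\bmod p_j(y)\big)\qquad\text{and}\qquad\big(X\bmod m_{j-1}(y),\ U\big),
\]
where $U$ is an independent uniform residue modulo $p_j(y)$. We claim that
\begin{equation}\label{eq:hybrid}
\EE_jd_j(y)\le2/r.
\end{equation}

Fix the coordinates of $y$ outside $I_j$, and hence $W=W_j(y)$. The remaining coordinates are determined by the prime $p=p_j(y)$. For each $p$, let $f_p$ be the indicator function of an event that attains the distance $d_j(y)$, so that
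\[
d_j(y)=\EE\,g_p(X,X),\qquad\text{where}\qquad g_p(u,x)=f_p(u,x)-\frac1p\sum_{v\bmod p}f_p(u,v).
\]
Since $m_{j-1}(y)$ divides $W$, the function $g_p(u,\cdot)$ depends only on $u\bmod W$. It has period $p$, mean zero and values in $[-1,1]$. Applying Lemma~\ref{lem:moment} once for each class $u\bmod W$, we find that $Q^{-1}\sum_pg_p(x,x)\le1/r$ for all but at most
\[
We^{0.8r}\le e^{0.83r}\le|A|/r
\]
elements $x\in A$. This proves \eqref{eq:hybrid}.

By the Chinese remainder theorem and the triangle inequality, the distance from $X\bmod m_h(y)$ to the uniform distribution is at most $\sum_jd_j(y)$. By \eqref{eq:hybrid}, this sum has mean at most $2h/r<1/8$, so it is less than $1/4$ for more than half of the vectors $y$. For such $y$, writing $m=m_h(y)$, more than half of the classes modulo $m$ contain at least $|A|/(2m)$ elements of $A$.

Given two $(r,k)$-sets $A$ and $B$, some $y$ has this property for both. By the pigeonhole principle there is then $u$ such that $A\cap(u+m\ZZ)$ and $B\cap(-u+m\ZZ)$ both have at least $k/(2m)$ elements. Now apply Lemma~\ref{lem:restrict} to the set of all moduli $m_h(y)$.
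\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quasi}]
By Lemmas~\ref{lem:sparse} and~\ref{lem:dense}, we have $\Psi(r)\le\exp(O((\log r)^2))\Psi(0.99r)$ for all $r$ above an absolute constant $r_0$. After $O(\log r)$ applications the argument is at most $r_0$, and $\Psi(r_0)\le e^{r_0}+1$.
\end{proof}

\section{An almost linear dependence on \texorpdfstring{$\log n$}{log n}}\label{sec:linear}

Proposition~\ref{prop:quasi} is wasteful when $\log k$ is much smaller than $r$. Our next aim is the following refinement.

\begin{proposition}\label{prop:linear}
For every $\gamma>0$ there is $C_1>0$ such that
\[
\psi(r,k)\le r^{1+\gamma}\exp\big(C_1(\log\log k)^3\big)
\]
for all $r\ge1$ and all integers $k\ge3$.
\end{proposition}

We will divide $r$ by a factor $R$ at a cost of only $R^{1+\gamma}$. To do so we take the sets $I_j$ to be almost all of $\Lambda$, so that $W_j(y)$ depends on very few coordinates. Fix a sufficiently large integer $w\ge4$ with $(w+1)/(w-3)\le1+\gamma$, and set
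\[
h=\lceil3\log k\rceil,\qquad\ell=w\lceil\log_2(8h)\rceil,\qquad Q=2^{\ell(w-1)},\qquad R=2^{\ell(1-3/w)}.
\]
Note that $8h\le2^{\ell/w}$ and $1<R\le Q$.

\begin{lemma}\label{lem:step}
If $r\ge Q^2$ and $0<k'\le k$, then $\psi(r,k')\le R^{1+\gamma}\,\psi(r/R,k'/4)$.
\end{lemma}

\begin{proof}
Let $P=e^{4r/Q}\ge e^{4Q}$. As $Q$ is large, $[P,2P]$ contains at least $Q^2\ge hQ$ primes. We use the construction of Section~\ref{sec:moduli} with $I_j=\Lambda\setminus J_j$, and let $\cM$ consist of all the numbers $W_j(y)$. Each of them is determined by $j$ and $y|_{J_j}$, so $|\cM|\le h2^\ell$.

We have $|I_i\cap I_j|=\ell(w-2)+|J_i\cap J_j|$. By \eqref{eq:W} and Lemma~\ref{lem:design}, $W_j(y)$ therefore has at most $Q2^{-\ell}e^{\ell/w}h$ prime factors. Since $\log(2P)\le5r/Q$, it follows that
\[
\log W_j(y)\le5he^{\ell/w}2^{-\ell}r\le2^{3\ell/w-\ell}r=r/R.
\]

Let $A$ be an $(r,k')$-set of size $\lceil k'\rceil\le k$. Our choice of $P$ gives $r/(Q\log P)=1/4$. So, by \eqref{eq:entropy}, we have $\EE_jH_j(y)\ge\log2$ whenever $|A\bmod W_j(y)|<|A|/4$. As $\sum_jH_j(y)\le\log k$, the proportion of pairs $(j,y)$ for which this occurs is at most
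\[
\frac{\log k}{h\log2}<\frac12.
\]
Thus, for any two such sets, there is an element of $\cM$ modulo which both meet at least $k'/4$ classes. The result follows from Lemma~\ref{lem:hash} with $D=4$, because $8|\cM|\le2^{\ell(1+1/w)}\le R^{1+\gamma}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Let $t\ge0$ be the least integer with $r/R^t<Q^2$, so that $R^t\le r$. Applying Lemma~\ref{lem:step} $t$ times gives
\[
\psi(r,k)\le R^{(1+\gamma)t}\,\psi(r/R^t,k/4^t)\le r^{1+\gamma}\,\Psi(Q^2).
\]
Since $\log Q=O_\gamma(\log\log k)$, Proposition~\ref{prop:quasi} completes the proof.
\end{proof}

\section{Counting large pieces of sumsets}\label{sec:cover}

Theorem~\ref{thm:constant} will follow by a union bound from the next proposition. In this section $0<\eta\le1/10$ is fixed, and all asymptotic notation may depend on $\eta$ but on no other parameter.

\begin{proposition}\label{prop:cover}
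Let $s,t\in\NN$ satisfy $s\le t\le s/\eta$ and $t\le(\log n)^{3-\eta}$. For each integer $4t/5\le m\le st$ there is a family $\cF_m$ of sets of size at least $m$, with
\[
|\cF_m|\le\exp\bigg(\Big(\frac1{1-3\eta}+o(1)\Big)\Big(\frac ms+\frac mt\Big)\log n\bigg),
\]
such that every sumset $A+B\subset[n]$ with $A,B\subset\ZZ$, $|A|=s$ and $|B|=t$ contains a member of some $\cF_m$.
\end{proposition}

The proof follows the scheme that Li~\cite{Li} used for difference sets: bound a dimension by a trace argument, place the sets in a small host, and approximate the popular sums inside the host. Counting by linear relations goes back to Green~\cite{Green}, and the two approximations come from~\cite{CDM} and~\cite{AP}. We give all the details, since we need the leading constant for two sets of different sizes. Fix $A$ and $B$ as in the proposition, and put $\lambda=\log\log n$, so that $\log(st)=O(\lambda)$.

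\begin{lemma}\label{lem:clean}
Let $\beta=\eta^2/(1+\log(st))$. There are $A'\subset A$, $B'\subset B$ and $F\subset A'+B'$, with $|A'|\ge(1-\eta)s$ and $|B'|\ge(1-\eta)t$, such that the following hold.
\begin{enumerate}
\item[(i)] Call $(a,b)\in A'\times B'$ \emph{missing} if $a+b\notin F$. Each $a\in A'$ lies in at most $\eta t$ missing pairs, and each $b\in B'$ lies in at most $\eta s$.
\item[(ii)] For each $x\in F$, the number $\nu(x)$ of pairs in $A'\times B'$ with sum $x$ is at least $\beta st/|F|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from $A$, $B$ and $A+B$, and delete elements that violate (i) or (ii), one at a time, until there are none. Deleting an element of $F$ creates at most $\beta st/|F|$ missing pairs. Summing the harmonic series, at most $\eta^2st$ missing pairs are ever created. Deleting an element of $A'$ destroys more than $\eta t$ of them, so this happens at most $\eta s$ times. In the same way, at most $\eta t$ elements of $B'$ are deleted.
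\end{proof}

Write $m=|F|$ and $K=m/s$. By (i), we have $m\ge(1-2\eta)t\ge4t/5$. Translating $A$ and $B$ in opposite directions, we may assume that $0\in A'$. Let $E$ be the bipartite graph between $A'$ and $B'$ formed by the pairs that are not missing. Let $\cH$ be the space of functions $\chi:F\to\RR$ for which there are $f:A'\to\RR$ and $g:B'\to\RR$ with
\begin{equation}\label{eq:hom}
\chi(a+b)=f(a)+g(b)\qquad\text{for all }(a,b)\in E.
\end{equation}
The following is a two-set version of~\cite[Lemmas 2.4 and 2.7]{Li}.

\begin{lemma}\label{lem:dim}
We have $(1-3\eta)\dim\cH\le m/s+m/t$.
\end{lemma}

\begin{proof}
Let $\cH'$ be the space of pairs $(f,g)$ that satisfy \eqref{eq:hom} for some $\chi$, and in which $f$ and $g$ have the same mean. We may add a constant to $f$ and subtract it from $g$, so $\cH'$ maps onto $\cH$. Give $\cH'$ the Euclidean norm defined by $\|(f,g)\|^2=t\sum_af(a)^2+s\sum_bg(b)^2$.

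Let $(f,g)\in\cH'$ have norm $1$. Since the means agree, the sum of $(f(a)+g(b))^2$ over $A'\times B'$ is at least $|B'|\sum_af(a)^2+|A'|\sum_bg(b)^2\ge1-\eta$. By (i), the missing pairs contribute at most $2\eta$. Hence
\begin{equation}\label{eq:trace}
\sum_{x\in F}\nu(x)\chi(x)^2\ge1-3\eta.
\end{equation}
On the other hand, $\chi(x)$ is the average of $f(a)+g(b)$ over a matching of $\nu(x)$ edges. The linear functional $(f,g)\mapsto\chi(x)$ therefore has squared norm at most $(1/s+1/t)/\nu(x)$. Summing \eqref{eq:trace} over an orthonormal basis of $\cH'$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:generators}
There are $d=O(K\lambda)$, $\rho=O(\lambda)$ and $\mathbf x=(x_1,\dots,x_d)\in F^d$ such that every $v\in A'\cup B'$ equals $\mathbf w_v\cdot\mathbf x$ for some $\mathbf w_v\in\ZZ^d$ with $\|\mathbf w_v\|_1\le\rho$.
\end{lemma}

\begin{proof}
Colour each edge of $E$ by its sum, so that the colour classes are matchings. An edge of colour $x$ leads from $v$ to $x-v$. It thus suffices to find $O(K\lambda)$ colours in which every vertex is joined to $0\in A'$ by a path of length $O(\lambda)$.

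Let $U$ and $U'$ be sets on opposite sides of $E$, where $U'$ contains at least half of its side. By (i), each vertex of $U$ has at least $s/5$ neighbours in $U'$. So some colour has at least $|U|/(5K)$ edges between $U$ and $U'$.

Starting from any non-empty set $U$ on one side, we can therefore choose $O(K)$ colours greedily in which $U$ has either $2|U|$ neighbours, or at least half of the other side as neighbours. Beginning with $\{0\}$, we reach half of one side in $O(\lambda)$ such rounds. Now use this half as $U'$, and let $U$ be the set of vertices on the other side that have not been reached. Each new colour removes a proportion at least $1/(5K)$ of $U$, so $O(K\lambda)$ colours reach that whole side in one more step. Repeating this once reaches the remaining vertices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
We assign to each pair $A,B$ a set $F'$ with $F\subset F'\subset A'+B'$, and let $\cF_m$ consist of the sets $F'$ that arise when $|F|=m$. Allowing repeated entries in $\mathbf x$, we may take $d$ and $\rho\ge1$ to be integers that depend only on $n,s,t$ and $m$.

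We first count the vectors $\mathbf x$. Let $V\subset\RR^d$ be the orthogonal complement of
\[
\{\mathbf w\in\ZZ^d:\|\mathbf w\|_1\le4\rho,\ \mathbf w\cdot\mathbf x=0\}.
\]
Given $\mathbf v\in V$, put $f(a)=\mathbf w_a\cdot\mathbf v$ and $g(b)=\mathbf w_b\cdot\mathbf v$. By the definition of $V$, the value $f(a)+g(b)$ depends only on $a+b$, and it equals $v_i$ when $a+b=x_i$. So $V$ embeds linearly in $\cH$. The space $V$ is determined by at most $d$ of the vectors $\mathbf w$, so there are at most $(2d+1)^{4\rho d}=\exp(O(K\lambda^3))$ choices for it. As $\mathbf x\in V\cap[n]^d$, there are then at most $n^{\dim V}$ choices for $\mathbf x$. By Lemma~\ref{lem:dim}, it remains to show that each $\mathbf x$ leads to at most $\exp(o(K\log n))$ sets $F'$.

The set $Y=\{\mathbf w\cdot\mathbf x:\mathbf w\in\ZZ^d,\ \|\mathbf w\|_1\le2\rho\}$ contains $A'$, $B'$ and $A'+B'$, and $\log|Y|=O(\lambda^2)$. We have two ways of choosing $F'$.

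In the first, keep each element of $A'$ and of $B'$ independently with probability $p=\min\{1,C\lambda\sqrt{K/s}\}$, where $C$ is a large constant, and call the resulting sets $A''$ and $B''$. By (ii), a given $x\in F$ lies outside $A''+B''$ with probability $(1-p^2)^{\nu(x)}\le1/(4m)$. By Markov's inequality, some outcome has both $F\subset A''+B''$ and $|A''|+|B''|\le2p(s+t)$. Take $F'=A''+B''$. As $A'',B''\subset Y$, there are $\exp(O(\lambda^3\sqrt{Ks}))$ possibilities.

In the second, let $q$ be the least prime modulo which the elements of $Y$ are distinct. At most $|Y|^2\log_2(4\rho n)$ primes divide a non-zero difference of elements of $Y$, so $\log q=O(\lambda^2)$. By Fourier inversion modulo $q$, the Cauchy--Schwarz inequality and Parseval's identity,
\[
\nu(z)=\sum_{\xi\bmod q}c_\xi\,e^{2\pi i\xi z/q}\quad\text{for all }z\in Y,\qquad\text{where}\qquad\sum_\xi|c_\xi|\le\sqrt{st}.
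\]
So $\nu(z)/\sqrt{st}$ is the mean of a random function that equals $\cos(2\pi\xi z/q+\arg c_\xi)$ with probability $|c_\xi|/\sqrt{st}$, and is zero with the remaining probability. This mean vanishes on $Y\setminus(A'+B')$, and by (ii) it is at least $\theta=\beta/K$ on $F$. By Hoeffding's inequality, some average of $O(\theta^{-2}\lambda^2)=O(K^2\lambda^4)$ samples is within $\theta/4$ of the mean everywhere on $Y$. Round each phase to the nearest multiple of $\theta/4$, and let $F'$ be the set of $z\in Y$ at which the resulting average exceeds $\theta/2$. Then $F\subset F'\subset A'+B'$. Each rounded sample is one of $O(q/\theta)$ functions, so there are $\exp(O(K^2\lambda^6))$ possibilities.

We use the first way if $K\ge s^{1/3}$, and the second otherwise. In both cases the logarithm of the number of possibilities is $O(Ks^{1/3}\lambda^6)$. This is $o(K\log n)$, because $s\le(\log n)^{3-\eta}$.
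\end{proof}

\section{Proof of the main results}\label{sec:proofs}

Throughout this section we write $\eps=1-\delta$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C_1$ be given by Proposition~\ref{prop:linear} with $\gamma/2$ in place of $\gamma$, and set $C=8C_1$. Let $k$ be the ceiling of the right-hand side of \eqref{eq:main}, and put $u=\log(3/\eps)>1$ and $v=\log\log n$. If $n$ is large in terms of $\gamma$, then
\[
\log k\le u+2v+C(\log u)^3+1\le\max\{u,v\}^2,
\]
and so
\[
C_1(\log\log k)^3\le C(\log u)^3+C(\log v)^3<C(\log u)^3+\gamma v/2.
\]
Proposition~\ref{prop:linear} now gives $\psi(\log n,k)<\eps k$. Hence there is a $(\log n,k)$-blocker of density at most $\eps$, and some translate $T$ of it has at most $\eps n$ elements in $[n]$. Take $S=[n]\setminus T$. If $A+B\subset[n]$ and $|A|,|B|\ge k$, then $A$ and $B$ are $(\log n,k)$-sets, so $A+B$ meets $T$.
\end{proof}

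\begin{proof}[Proof of Theorem~\ref{thm:constant}]
Let $S$ be a uniformly random subset of $[n]$ of size $\lceil\delta n\rceil$. In our range of $\delta$ we have $1\le L\le(\log n)^{3-\gamma}$ and $\log(n/\lceil\delta n\rceil)=(1-o(1))\log(1/\delta)$. So $S$ contains a given set of at least $m$ elements with probability at most $n^{-(1-o(1))m/L}$.

Suppose that $A+B\subset S$, where $|A|\le|B|$ and $1/|A|+1/|B|\le(1-\gamma)/L$. If either set has more than $\lceil4L/\gamma\rceil$ elements, replace it by a subset of that size. The resulting sizes $s$ and $t$ satisfy
\[
L<s\le t\le\frac{5L}{\gamma}\qquad\text{and}\qquad\frac1s+\frac1t\le\frac{1-\gamma/2}{L}.
\]
Proposition~\ref{prop:cover} applies with $\eta=\gamma/20$, and shows that $S$ contains a member of some $\cF_m$, where $m\ge4t/5>4L/5$. Since $(1-\gamma/2)/(1-3\eta)\le1-\gamma/3$, for given $s$, $t$ and $m$ this has probability at most
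\[
n^{-(\gamma/3-o(1))m/L}\le n^{-\gamma/5}.
\]
There are $(\log n)^{O(1)}$ triples $(s,t,m)$, so $S$ has the required property with high probability.
\end{proof}

We next prove the lower bound quoted in the introduction. It combines the usual K\H{o}v\'ari--S\'os--Tur\'an count with Dirichlet's pigeonhole argument.

\begin{proposition}\label{prop:lower}
There is $c>0$ such that $\phi(\delta,n)\ge c\min\{n,\eps^{-1}\log n\}$ for all large $n$ and all $1/2\le\delta<1$.
\end{proposition}

\begin{proof}
Let $S\subset[n]$ have at least $\delta n$ elements, and let $k<M<n$. Choose a $k$-element set $A\subset[M]$ uniformly at random, and let $B=\{b\in[n-M]:A+b\subset S\}$. If $b+[M]$ has $z_b$ elements outside $S$, then $b\in B$ with probability at least $(1-z_b/(M-k))_+^k$. As $\sum_bz_b\le\eps nM$, convexity gives
\begin{equation}\label{eq:KST}
\EE|B|\ge(n-M)\Big(1-\frac{\eps nM}{(n-M)(M-k)}\Big)_+^k.
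\end{equation}
If $\eps\ge n^{-1/2}$, take $M=\lfloor n/10\rfloor$ and $k=\lfloor(\log n)/(10\eps)\rfloor$. Since $1-3\eps/2\ge e^{-3\eps}$ for $\eps\le1/2$, we get $\EE|B|\ge0.9ne^{-3\eps k}\ge0.9n^{0.7}\ge k$, as required.

If $\eps<n^{-1/2}$, let $N=\lfloor\min\{n,(\log n)/(20\eps)\}\rfloor\ge\sqrt n$. Some interval $u+[N]\subset[n]$ has $d\le2\eps N\le(\log n)/10$ elements outside $S$, say $u+x_1,\dots,u+x_d$. Choose a prime $p\in[N/8,N/4]$. As $8^d<p$, there is $\xi\not\equiv0\pmod p$ such that every $\xi x_i/p$ is within $1/8$ of an integer. Let $A$ be the set of $x\in[p]$ for which the fractional part of $\xi x/p$ lies in $[1/8,3/8]$. Then $|A|\ge N/40$, and $A+A$ is a subset of $[N]$ containing no $x_i$. Hence $A+(u+A)\subset S$.
\end{proof}

The inequality \eqref{eq:KST} holds for every $\delta$. For fixed $\delta$, take $M=\lfloor n/\log n\rfloor$ and $k=\lfloor(1-\gamma)L\rfloor$. We find that every set of density $\delta$ contains a sumset with $|A|=k$ and $|B|\ge n^{\gamma-o(1)}$, which is the optimality claimed after Theorem~\ref{thm:constant}.

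\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
The lower bound is Proposition~\ref{prop:lower}. For the upper bound we may assume that $\gamma\le1$. If $\eps\ge1/\log n$, then Theorem~\ref{thm:constant} gives $\phi(\delta,n)\le4L\le4\eps^{-1}\log n$. Otherwise we apply Theorem~\ref{thm:main} with $\gamma/2$, and note that both $(\log n)^{\gamma/2}$ and the exponential factor in \eqref{eq:main} are $O_\gamma(\eps^{-\gamma/2})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alon}]
We may assume that $\gamma\le1$. Apply Theorem~\ref{thm:main} to $[2n]$ with $\eps=t/(2n)$, and let $k$ be the ceiling of the bound in \eqref{eq:main}. Let $T\subset\ZZ/n\ZZ$ be a set of size $t$ containing the residues of $[2n]\setminus S$. An independent set of size $2k$ would split into two disjoint $k$-element sets $A,B\subset[n]$ with $A+B\subset S$, which is impossible. Increasing $C$ gives the stated bound.
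\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Our results determine $\phi(\delta,n)$ up to a factor $L^{o(1)}$ for $1/2\le\delta\le1-(\log n)/n$, but they fall short of its order of magnitude when $1-\delta\le(\log n)^{-2}$.

\begin{question}
Is $\phi(\delta,n)=O\big((\log n)/(1-\delta)\big)$ uniformly for $1/2\le\delta<1$?
\end{question}

A positive answer would give Alon's conjecture for cyclic groups with a single logarithm. For the conjecture itself, it would suffice to prove that $\Psi(r)\le r^{O(1)}$. The exponent $3$ in Proposition~\ref{prop:quasi} arises because there are $O(\log r)$ rounds, each of which uses a fresh vector $y$ of $O((\log r)^2)$ bits. Our construction also relies on congruences throughout, so it does not improve the bound of Alon and Pham~\cite{AP} for random sets.

Finally, Kra, Moreira, Richter and Robertson~\cite[Question 4.11]{KMRR} asked whether $\phi(\delta,n)/\log n$ converges for fixed $\delta$. This remains open: Theorem~\ref{thm:constant} and~\cite{HH} leave a factor of $2$, as in the Zarankiewicz problem for graphs of fixed density.

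\end{document}
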